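# The exact Bartnik mass of non-round spheres with small mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a non-round metric on the 2-sphere. We prove that every outer-minimizing extension of $(g,H)$ with $H$ sufficiently small satisfies the full Penrose inequality $m\ge\sqrt{|\Sigma|/16\pi}$, although its boundary need not be minimal. For such data with $H>0$ and $\lambda_1(-\Delta+K_g)\ge0$, this determines the Bartnik mass exactly. It also gives the optimal form, for small $H$, of the extension theorem of Cabrera Pacheco, Cederbaum, McCormick and Miao. For $K_g>0$ and arbitrary $H>0$ we prove a mass bound whose error is quadratic in the deviation of $g$ from roundness.

## 1. Known results and new results

Let $B\subset\mathbb R^3$ be the open unit ball, $M=\mathbb R^3\setminus B$ and $\Sigma=\partial M$. Unit normals $\nu$ point toward infinity, and $H=\operatorname{div}\nu$.

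An *admissible extension* of $(g,H)$ is a smooth asymptotically flat metric on $M$, with integrable scalar curvature $R\ge0$, for which $\Sigma$ is outer-minimizing and has metric $g$ and mean curvature $H$. This forces $H\ge0$. The Bartnik mass $\mathfrak m_B(g,H)$ is the infimum of the ADM masses $m$ of admissible extensions. Put
$$|\Sigma|_g=4\pi r_o^2,\qquad \tau=\frac1{8\pi r_o}\int_\Sigma H .$$

Call an extension with $R\ge 0$ *good* if it is Schwarzschild outside a compact set and is foliated by mean convex spheres that eventually are the symmetric ones. Good extensions are admissible and contain no closed minimal surface.

**Previous results.**

- Huisken and Ilmanen [HI] proved that $\mathfrak m_B$ is at least the Hawking mass $\mathfrak m_H$. For constant $H$, $\mathfrak m_H=\frac{r_o}2(1-\tau^2)$. Mantoulidis and Schoen [MS] proved equality when $H=0$ and $\lambda_1(-\Delta+K_g)>0$.
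- For $K_g>0$ and small constant $H>0$, Theorem 1.1 of [CCMM] gives good extensions of every mass
$$m>\Big[1+\Big(\frac{\alpha\tau^2}{\beta-(1+\alpha)\tau^2}\Big)^{1/2}\Big]\mathfrak m_H,\tag{1.1}$$
where $\alpha,\beta$ depend on a path from $g$ to a round metric. Refinements and related bounds are in [LS, MWX, CM, MP].
- Miao and Xie [MX] proved $\mathfrak m_B\le r_o/2$ for $K_g>0$ and $H>0$. After [CM], Chau and Han [CH, Theorem 1.1] constructed good extensions of every mass $m>r_o/2$ whenever $\lambda_1(-\Delta+K_g)\ge0$ and $H>0$.
- Anderson [An, Proposition 3.1] showed that non-round data with small $H$ have no outer-minimizing static vacuum extension.

For non-round $g$ and small $H>0$, these results leave the gap $\mathfrak m_H\le\mathfrak m_B\le r_o/2$. We close it.

**Theorem 1.** *For every non-round metric $g$ on $\Sigma$ there is $\varepsilon(g)>0$ such that every admissible extension of $(g,H)$, for any function $H\le\varepsilon(g)$, has*
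$$m\ge r_o/2 .$$
*The inequality is strict if the interior of $M$ contains no closed minimal surface.*

Together with the existence theorem of [CH], this gives:

**Corollary 2.** *Let $g$ be non-round with $\lambda_1(-\Delta+K_g)\ge0$, and let $0<H\le\varepsilon(g)$. Then*
$$\mathfrak m_B(g,H)=r_o/2,$$
*and a good extension of mass $m$ exists if and only if $m>r_o/2$. For constant $H$, the optimal factor in (1.1) is exactly $(1-\tau^2)^{-1}$.*

Thus the Bartnik mass is independent of $H$ in this range. This fails for round $g$, where $\mathfrak m_B=\mathfrak m_H$ for constant $H$. Our $\varepsilon(g)$ comes from an argument by contradiction and is not explicit.

The next result treats the complementary regime. Let $K_g>0$. As in [CCMM], let $g(t)$, $0\le t\le1$, be a smooth path of positively curved metrics from $g$ to a round metric, all with the same area form. Write $\operatorname{av}$ for the average over $\Sigma$, and set
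$$\alpha=\tfrac14\max|g'|^2,\qquad \omega=\sup_{t<1}\frac{1-\big(r_o\operatorname{av}\sqrt{K_{g(t)}}\big)^2}{(1-t)^2},\qquad \ell=\frac{1-\tau^2}{\log(1/\tau^2)},$$
with $\ell=1$ if $\tau=1$. By Gauss–Bonnet, the numerator in $\omega$ is the variance of $r_o\sqrt{K_{g(t)}}$, so $\omega$ is finite.

**Theorem 3.** *For every function $H>0$, there is a good extension of every mass*
$$m>\frac{r_o}2\Big(1-\tau^2+\frac\alpha2\ell+\frac{\pi^2}3\omega\ell^2\Big).$$
*In particular, suppose $g$ is within a small $C^{2,1/2}$ distance $\theta$ of the unit round metric, $H$ is constant and $\tau\le1$. Then $0\le\mathfrak m_B-\mathfrak m_H\le C\theta^2\ell$.*

For comparison, (1.1) gives an error of order $\theta\tau$. Second-order expansions near the Euclidean sphere were obtained in [Wi] using static extensions.

## 2. Tools

**Spinors.** Let $\mathcal D$ be the three-dimensional Dirac operator. We call $\psi$ *harmonic* if $\mathcal D\psi=0$. Inner products are linear in the first slot, and $(\cdot,\cdot)_S$ is the integrated pairing on a surface $S$.

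The operator $D_S=\nabla_\nu+\nu\cdot\mathcal D+H/2$ is the intrinsic Dirac operator of $S$. It anticommutes with $\Gamma=i\nu\cdot$. A spinor on $S$ is *positive* or *negative* if $\Gamma\psi=\pm\psi$, and we decompose $\psi=\psi^++\psi^-$ accordingly. We omit the subscript when $S=\Sigma$.

Let $\mathcal P\subset H^{1/2}(\Sigma)$ be the closed span of the eigenspinors of $D$ with positive eigenvalue. Then $\Gamma\mathcal P\perp\mathcal P$.

Let $W$ be the compact region between $\Sigma$ and a disjoint smooth enclosing surface $S$. For $H^1$ spinors on $W$ set
$$Q(\psi,\vartheta)=\int_W\Big(\langle\nabla\psi,\nabla\vartheta\rangle+\tfrac R4\langle\psi,\vartheta\rangle\Big)+\tfrac12\int_SH\langle\psi,\vartheta\rangle-\tfrac12\int_\Sigma H\langle\psi,\vartheta\rangle .$$
The Lichnerowicz and Green formulas give
$$Q(\psi,\vartheta)=\int_W\langle\mathcal D\psi,\mathcal D\vartheta\rangle+(D_S\psi,\vartheta)_S-(D\psi,\vartheta),\tag{2.1}$$
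$$(\Gamma\psi,\vartheta)_S=(\Gamma\psi,\vartheta)\quad\text{if $\psi,\vartheta$ are harmonic.}\tag{2.2}$$

**Quoted results.** In (T1), (T2) and (T4), $M$ is asymptotically flat with $R\ge0$.

**(T1)** [HI; see also BFM for general decay rates.] Least-area enclosures $S=\partial\Omega$, $\Omega\supset B$, exist. They are $C^{1,1}$, smooth and minimal off $\Sigma$, and satisfy $0\le H_S=H_\Sigma$ a.e. on $S\cap\Sigma$. They are connected, since in $\mathbb R^3$ extra components can be deleted or filled in. They satisfy
$$m\ge\sqrt{\frac{|S|}{16\pi}}\Big(1-\frac1{16\pi}\int_SH^2\Big).$$

**(T2)** [Mi.] If $\Delta u=0$, $u|_\Sigma=1$ and $u\to0$ at infinity, then
$$\Big(\frac1\pi\int_\Sigma|\nabla u|^2\Big)^{1/2}\le1+\Big(\frac1{16\pi}\int_\Sigma H^2\Big)^{1/2}.$$

**(T3)** [Bä.] The least eigenvalue $\lambda_D$ of $|D|$ satisfies $\lambda_D\ge1/r_o$, with equality only for round $g$.

**(T4)** [Witten's argument with spectral boundary conditions; He, BC.] If $\frac12\int_\Sigma H|e|^2\le(De,e)$ for all $e\in\mathcal P$, then $m\ge0$. Indeed, the hypothesis makes $\mathcal D$ coercive under the self-adjoint condition $\psi|_\Sigma\in\mathcal P$. So a Witten spinor exists, and the boundary term in the mass formula is nonnegative.

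**(T5)** [BB.] On $W$, the conditions "$\psi|_\Sigma\in\mathcal P$, $\psi|_S$ positive" and "$\psi|_\Sigma\in\mathcal P$, $\psi|_S$ negative" are elliptic and mutually adjoint. Suppose neither admits a nonzero harmonic spinor. Then there is an $H^1$ spinor with any prescribed $\mathcal D\psi\in L^2$, $\psi^-|_S\in H^{1/2}$, and $\psi|_\Sigma\in H^{1/2}$ modulo $\mathcal P$. The same holds with $\psi^+$ in place of $\psi^-$, and after twisting by a unitary connection on the trivial line bundle.

## 3. Proof of Theorem 1

The main new ingredient is a stable form of the strong maximum principle. It assumes no ambient curvature bound other than $R\ge0$. From now on, $r_o=1$.

**Proposition 4.** *Let $\gamma_j$ be smooth metrics on $M$ with $R\ge0$ that induce $g$ on $\Sigma$ and satisfy $H_\Sigma\le\varepsilon_j$, where $0<\varepsilon_j\to0$. Let $\Omega_j\supset B$ be bounded domains whose boundaries $S_j$ are connected, are $C^{1,1}$, have $H\ge0$ a.e., and meet $\Sigma$. Let $u_j$ be smooth functions with $0\le u_j\le1$, $u_j|_\Sigma=1$ and $\sup_j\int_M|\nabla u_j|^2<\infty$. Then*
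$$\liminf_{j\to\infty}\int_{S_j}u_j\ge4\pi .$$

We prove this in Section 4.

Suppose Theorem 1 fails. Then there is a sequence of admissible extensions $\gamma$ with $H\le\varepsilon\to0$ and $m\le\frac12$, which have no interior closed minimal surface when $m=\frac12$. We suppress the index. Let $u$ be as in (T2), and define $c$ by
$$4\pi c=\int_M|\nabla u|^2=\int_\Sigma|\nabla u|.$$
By (T2), $c$ is bounded.

**Step 1: $\liminf c\ge\frac12$.** In the spirit of Bray [Br], consider $\gamma_s=(1+su)^4\gamma$ for $0\le s\le\varepsilon$. This metric has $R\ge0$ and mass $m+2sc$. Its rescaling $\hat\gamma_s=(1+s)^{-4}\gamma_s$ satisfies $\hat\gamma_s\le\gamma$ and induces $g$ on $\Sigma$. It also has $H_\Sigma\le\varepsilon$, because $\partial_\nu u<0$.

Let $A(s)$ be the least $\gamma_s$-area of an enclosure, and define the continuous function
$$F(s)=\sqrt{A(s)/16\pi}-m-2sc.$$
Then $F(0)=\frac12-m\ge0$, and (T1) gives $F\le\varepsilon^2$. Hence $F(s)-\sqrt\varepsilon\,s$ attains its maximum over $[0,\varepsilon]$ at some $s_*<\varepsilon$.

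For $s>s_*$, a minimizer $S_s$ satisfies
$$4(s-s_*)\int_{S_s}u\,dA_\gamma\le A(s)-A(s_*)\le16\pi(1+\varepsilon)^2(2c+\sqrt\varepsilon)(s-s_*).$$
The first inequality uses $S_s$ as a competitor for $A(s_*)$. The second uses the maximality of $s_*$ and the bound $A\le4\pi(1+\varepsilon)^4$.

Let $s\downarrow s_*$. The minimizers stay in a bounded set, since large coordinate spheres are mean convex. Compactness and lower semicontinuity give a $\gamma_{s_*}$-minimizer $S$ with
$$\int_Su\,dA_\gamma\le4\pi(1+\varepsilon)^2(2c+\sqrt\varepsilon).\tag{3.1}$$

Suppose $S\cap\Sigma=\emptyset$. Then $S$ is minimal, and (T1) gives
$$0\ge F(s_*)\ge F(0)+\sqrt\varepsilon\,s_*.$$
So $s_*=0$, $m=\frac12$, and $S$ is an interior minimal surface of $\gamma$. This was excluded.

Thus $S$ meets $\Sigma$. Proposition 4 for $\hat\gamma_{s_*}$, together with (3.1), gives $\liminf c\ge\frac12$.

**Step 2: contradiction.** By (T2) and Step 1,
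$$\int_\Sigma(2|\nabla u|-1)^2\le4\pi(1+\varepsilon/2)^2-16\pi c+4\pi\le o(1).$$
By (T3) we can fix $\lambda$ with $1<\lambda<\lambda_D$. The metric $(1+\lambda(1-u))^4\gamma$ has $R\ge0$ and induces $g$. Its boundary mean curvature $\tilde H=H+4\lambda|\nabla u|$ tends to $2\lambda$ in $L^2$. Since $H^{1/2}\subset L^4$,
$$\tfrac12\int_\Sigma\tilde H|e|^2\le(\lambda/\lambda_D+o(1))\,(De,e)\qquad(e\in\mathcal P).$$
By (T4), its mass is eventually nonnegative. But that mass is
$$(1+\lambda)^2\Big(m-\frac{2\lambda c}{1+\lambda}\Big),$$
which is eventually negative because $m\le\frac12$, $\liminf c\ge\frac12$ and $\lambda>1$. ∎

## 4. Proof of Proposition 4

We construct almost parallel spinors between $\Sigma$ and $S$, starting from a spinor on $\Sigma$ with a simple pole at a contact point. Such a pole just fails to be square integrable. A weak magnetic field, given by the gradient of a harmonic function, softens it enough.

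We suppress $j$. Limits and $o(1)$ refer to $j\to\infty$, and $j$ is always large. Constants $C,c>0$ are independent of $j$ and of the scale $\sigma$ introduced below. Put $t=\sqrt\varepsilon$.

### 4.1. Smoothing

Identify $(\Sigma,g)$ conformally with the unit sphere, and let $|x-y|$ be the chordal distance. Fix $p\in S\cap\Sigma$ and write $|x|=|x-p|$.

In Fermi coordinates near $p$, the surface $S$ is a $C^{1,1}$ graph over $\Sigma$, tangent at $p$. So there are $L\ge1$ and $0<\sigma_0\le\varepsilon/L$, depending on $j$, with the following properties over $\{|x|\le3\sigma_0\}$:

- the graph has height at most $\frac L2|x|^2$;
- its normal makes an angle at most $\frac L2|x|$ with the vertical;
- the metric near it is 2-bi-Lipschitz to the product metric.

Choose $0<\rho\le\sigma_0$ with
$$L\rho^{t/4\pi}\le\varepsilon .\tag{4.1}$$

Now write all of $S$ as a graph over a nearby smooth surface, push it slightly outward, and mollify. This gives smooth enclosing surfaces that are disjoint from $\Sigma$ and converge to $S$ in $C^1$. Mean curvature is linear in second derivatives, so its negative part $H_-$ tends to zero uniformly.

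For fixed $j$, the enclosed domains have uniform Poincaré and trace inequalities in $BV$. Let $S'$ be one of the approximants and $W'$ the region between $\Sigma$ and $S'$. Apply these inequalities to $v^2$, extended by zero to $B$, and absorb the term $\int|v||\nabla v|$. This gives
$$\int_{S'}v^2\le C_j\Big(\int_{W'}|\nabla v|^2+\int_\Sigma v^2\Big).$$

We may therefore replace $S$ by an approximant, changing $\int_Su$ by at most $\varepsilon$, so that the following hold for the connected region $W$ between $\Sigma$ and $S$:
$$\text{height}\le L(|x|^2+\sigma_0^2\rho^2),\quad\text{angle}\le L(|x|+\sigma_0\rho)\qquad(|x|\le3\sigma_0),\tag{4.2}$$
$$\int_SH_-v^2\le\int_W|\nabla v|^2+\frac\varepsilon2\int_\Sigma v^2\qquad(v\in H^1(W)).\tag{4.3}$$

### 4.2. Rescaling and energy

For $\sigma\in[\sigma_0,1]$, divide all lengths by $\sigma$, including $|x-y|$. *Everything below refers to the rescaled metric.* Then $H_\Sigma\le\varepsilon\sigma$, and (4.3) holds with $\varepsilon\sigma$ in place of $\varepsilon$. Put $r=(|x|^2+\rho^2)^{1/2}$.

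Let $Z\subset W$ be the union of the vertical segments from $\{|x|\le\rho\}$ to $S$. By (4.2), its height is at most $2L\rho^2$, and the angle at its top is at most $2L\rho$.

Norms $\|\cdot\|_q$ are taken on $\Sigma$. Using a fixed unitary trivialization of the spinor bundle of $(\Sigma,g)$, set
$$\|\psi\|_*^2=(|D|\psi,\psi),\qquad[\psi]^2=\iint\frac{|\psi(x)-\psi(y)|^2}{|x-y|^3}\,dx\,dy .$$
The standard Sobolev and Hardy inequalities give
$$\|\psi\|_*\simeq\|\psi\|_4+[\psi],\qquad\int_\Sigma\frac{|\psi(x)|^2}{|x-y|}\,dx\le C\|\psi\|_*^2 .\tag{4.4}$$
For functions, $(\Lambda v,v)\simeq[v]^2$, where $\Lambda=\sqrt{-\Delta_\Sigma}$. All these inequalities are scale invariant, so their constants do not depend on $\sigma$. Hölder's inequality also gives $\varepsilon\sigma\|\psi\|_2^2\le C\varepsilon\|\psi\|_4^2$.

Define the energy
$$\mathcal E(\psi)=\int_W\Big(|\nabla\psi|^2+\tfrac R4|\psi|^2\Big)+\tfrac12\int_SH_+|\psi|^2+\int_\Sigma\big(\varepsilon\sigma-\tfrac H2\big)|\psi|^2 ,$$
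all of whose integrands are nonnegative. By (4.3) and Kato's inequality,
$$Q(\psi,\psi)\ge\tfrac12\mathcal E(\psi)-\varepsilon\sigma\|\psi\|_2^2,\qquad|Q(\psi,\vartheta)|\le2\sqrt{\mathcal E(\psi)\mathcal E(\vartheta)} .\tag{4.5}$$
With (2.1), this yields
$$\mathcal E(\psi)+\|\psi\|_*^2\le2\int_W|\mathcal D\psi|^2\quad\text{if }\psi|_\Sigma\in\mathcal P\text{ and }(D_S\psi,\psi)_S=0.\tag{4.6}$$
So (T5) applies.

Moreover, $D_S$ is invertible, whatever the genus of $S$. To see this, let $\xi\in\ker D_S$ be positive or negative. Take a harmonic $\psi$ with $\psi|_\Sigma\in\mathcal P$ whose corresponding part on $S$ is $\xi$. Then $(D_S\psi,\psi)_S=0$, so (4.6) forces $\psi=0$, and hence $\xi=0$.

### 4.3. A flux, and reduction to one scale

Choose smooth probability densities $\zeta\le C$ and $\delta\le C\rho^{-2}$ on $\Sigma$, supported in $\{|x|\le1\}$ and $\{|x|\le\rho\}$ respectively. Let $\zeta$ depend continuously on $\sigma$. Put $w=1+r^{-2}$ and
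$$\mathcal B(v)=\int_W|\nabla v|^2+(\Lambda v,v)+\int_\Sigma wv^2 .$$

Let $h$ minimize $\mathcal B(h)-2\int_\Sigma\zeta h$ among functions vanishing on $S$. It is the smooth solution of the elliptic problem
$$\Delta h=0\ \text{ in }W,\qquad h|_S=0,\qquad-\partial_\nu h+\Lambda h+wh=\zeta\ \text{ on }\Sigma .$$
Since $\Lambda h\ge0$ at a maximum of $h|_\Sigma$, and $\Lambda h\le0$ at a minimum, the maximum principle gives $0\le h\le C$. Also $\mathcal B(h)=\int_\Sigma\zeta h\le C$.

The flux
$$\kappa(\sigma)=\int_S|\nabla h|=-\int_\Sigma\partial_\nu h=1-\int_\Sigma wh\in[0,1]$$
is continuous in $\sigma$. Testing the equation with $\eta\in H^1(W)$, $0\le\eta\le1$, gives
$$\kappa\ge\int_S\eta|\nabla h|\ge\int_\Sigma\zeta\eta-\Big(\mathcal B(\eta)\int_\Sigma\zeta h\Big)^{1/2}.\tag{4.7}$$

Stereographic projection from $p$ and conformal covariance turn a constant spinor on $\mathbb R^2$ into a positive spinor $G$ on $\Sigma\setminus\{p\}$. After multiplication by a constant, it satisfies
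$$DG=0,\qquad|G|\simeq|x|^{-1},\qquad|\partial G|\le C|x|^{-2}.$$
For large fixed $N$, let $A_N=\{1/N\le|G|\le N\}$.

**Lemma 5.** *Let $\sigma=\sigma_j\in[\sigma_0,1]$ be scales with $\kappa\ge\frac12$.*

*(a) There are $\eta\in H^1(W)$ with $0\le\eta\le1$, $\mathcal B(\eta)\le C_N$ and $\int_{A_N}(1-\eta)\to0$.*

*(b) If functions $u$ satisfy $0\le u\le C$ and $\int_W|\nabla u|^2+[u]^2\le C$, then $\int_Su\ge\int_{A_N}u-o(1)$.*

*Proof of Proposition 4 from Lemma 5.* We first show that $\kappa\ge\frac12$ along any subsequence, at any scales, forces $\kappa\to1$. Part (b) with $u=h$ gives $\int_{A_N}h\to0$. Since $\int_{\Sigma\setminus A_N}\zeta\le CN^{-2}$ and $N$ is arbitrary, $\int\zeta h\to0$. Then (a) and (4.7) give $\kappa\to1$. Consequently, for large $j$, the function $\kappa(\sigma)$ never equals $\frac12$.

Next consider $\sigma=\sigma_0$. By (4.2), the height of $S$ over $\{|x|\le3\}$ is at most $10\varepsilon$. Integrating along vertical segments gives $\int\zeta h^2\le C\varepsilon\mathcal B(h)\to0$. In (4.7), use a cutoff of $|x|$ that equals $1$ on $[1/N,1]$ and is supported in $[1/2N,2]$. Extend it constantly along the segments and by zero elsewhere in $W$. It has $\mathcal B(\eta)\le C_N$, so $\kappa(\sigma_0)\to1$.

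By continuity, $\kappa(1)>\frac12$ for large $j$. Apply (b) at $\sigma=1$ to the given functions $u$. This gives
$$\liminf\int_Su\ge\liminf|A_N|\ge4\pi-CN^{-2}.$$
Let $N\to\infty$. ∎

It remains to prove Lemma 5, so assume $\kappa\ge\frac12$.

### 4.4. The magnetic potential

The function $\mu=wh+\kappa\delta$ is a probability density on $\Sigma$, and $\mu\le C(1+|x|^{-2})$. Solve
$$\Delta_\Sigma f=\partial_\nu h+\kappa\delta=(\mu-\zeta)+\Lambda h$$
by $f=f_1+f_2$, where
$$f_1(x)=\frac1{2\pi}\int\log|x-y|\,(\mu-\zeta)(y)\,dy+\text{const},\qquad f_2=-\Lambda^{-1}(h-\operatorname{av}h).$$
Choose the constant so that
$$f_1(x)=\frac1{2\pi}\int\log\frac{|x-y|}{(1+|x|)(1+|y|)}\,\mu(y)\,dy+O(1).\tag{4.8}$$

Put $d_x=\frac12\min(1,|x|)$. We claim that
$$-C-C\big|\log|x|\big|\le f(x)\le C+\tfrac1{4\pi}\log\min(1,r),\tag{4.9}$$
$$|f(x)-f(y)|\le C(|x-y|/d_x)^{3/4}\quad\text{for }|x-y|\le d_x,\tag{4.10}$$
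$$\int_\Sigma|df|\,|e|^2\le C\|e\|_*^2\quad\text{for all spinors }e.\tag{4.11}$$

For $f_2$, note that $\|h\|_1+\|h\|_\infty\le C$. The kernel of $\Lambda^{-1}$ is $O(|x-y|^{-1})$ and has gradient $O(|x-y|^{-2})$, uniformly in $\sigma$. So $f_2$ is bounded in $C^{3/4}$. Also $\|df_2\|_2\le\|h\|_2\le C$.

For $f_1$, the logarithm in (4.8) is nonpositive. Keeping only the part $\kappa\delta\ge\delta/2$ of $\mu$ gives the upper bound in (4.9). The quotient in (4.8) is at least $\min(1,|x-y|)(2+|x|)^{-2}$, and $\mu\le Cd_x^{-2}$ within distance $d_x$ of $x$. These two facts give the lower bound. Finally,
$$|df_1|(x)\le C\int\frac{(\mu+\zeta)(y)}{|x-y|}\,dy\le\frac C{d_x}.$$
This gives (4.10), and its first inequality together with (4.4) gives (4.11).

Let $\varpi:Z\to\Sigma$ be the vertical projection. The smooth 2-form $*dh+\kappa\,\varpi^*(\delta\,dA)$ on $W$ is closed and has integral zero over $\Sigma$. By Alexander duality, $\Sigma$ generates $H_2(W;\mathbb R)$, so the form is exact. Since $H^1(\Sigma;\mathbb R)=0$, we can choose a real 1-form $a$ on $W$ with
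$$da=*dh+\kappa\,\varpi^*(\delta\,dA),\qquad a|_{T\Sigma}=*_\Sigma\,df .$$

### 4.5. Almost parallel twisted spinors

For $s\in\{t,2t\}$, let $\nabla^s=\nabla\pm isa$, and define $\mathcal D^s,D^s,\mathcal E^s$ using this connection. On positive spinors, rotating a tangent vector by a right angle multiplies its Clifford action by $\pm i$. We can therefore fix the sign in $\nabla^s$ so that
$$D^s\chi=\exp(sf)\,D(\exp(-sf)\chi)\quad\text{for positive }\chi.$$

**The twisted inequality.** Let $\mathcal D^s\psi=0$, with $\psi|_S$ positive or negative. The twisted version of (2.1) has one extra term, $\pm s\int_W\langle J,*da\rangle$, where $J(X)=\langle iX\cdot\psi,\psi\rangle$.

The current $J$ is divergence free and $h|_S=0$. Hence
$$\Big|\int_W\langle J,dh\rangle\Big|=\Big|\int_\Sigma h\langle\Gamma\psi,\psi\rangle\Big|\le\int_\Sigma h|\psi|^2 .$$
The rest of $da$ is supported in $Z$. Integration along vertical segments bounds its contribution by
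$$C\rho^{-2}\int_Z|\psi|^2\le CL\int_{\{|x|\le\rho\}}|\psi|^2+CL^2\rho^2\mathcal E^s(\psi).$$
The first inequality in (4.5) also holds for $\nabla^s$, and $L\rho\le\varepsilon$. We conclude that
$$\tfrac14\mathcal E^s(\psi)+(D^s\psi,\psi)\le\int_\Sigma V|\psi|^2,\qquad V=\varepsilon\sigma+2th+CL\mathbf 1_{\{|x|\le\rho\}} .\tag{4.12}$$

Here $\|V\|_2\to0$. By (4.11), $(D^se,e)\ge(1-Ct)\|e\|_*^2$ for $e\in\mathcal P$. Thus (4.12) shows that (T5) applies to $\mathcal D^s$.

**The spinors.** Put
$$\chi^s=\exp(sf)\min(1,|x|/\rho)^2\,G .$$
Solve $\mathcal D^s\psi^s=0$, with $\psi^s|_S$ positive and $\psi^s|_\Sigma=\chi^s+e^s$ for some $e^s\in\mathcal P$. We claim that
$$\mathcal E^s(\psi^s)+\|e^s\|_*^2\to0 .\tag{4.13}$$

By (4.9), $|\chi^s|\le Cr^{-1}\min(1,r)^{t/4\pi}$. Therefore
$$\int_\Sigma V|\chi^s|^2\le C\varepsilon\sigma\Big(\frac1t+\log\frac2\sigma\Big)+Ct\int_\Sigma wh+CL\rho^{t/2\pi}\to0 .$$

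The spinor $D^s\chi^s$ is negative, is supported in $\{|x|\le\rho\}$, and is bounded by $C\rho^{-2+t/4\pi}$. Since $\psi^s$ is positive at the top of $Z$, parallel transport along the vertical segments gives
$$\begin{aligned}\int_{\{|x|\le\rho\}}|(\psi^s)^-|&\le C\int_Z|\nabla^s\psi^s|+CL\rho\int_{\{|x|\le\rho\}}|\psi^s|\\&\le CL\rho^2\big(\mathcal E^s(\psi^s)^{1/2}+1+\|e^s\|_*\big).\end{aligned}$$
By (4.1), it follows that
$$|(D^s\chi^s,\psi^s)|\le C\varepsilon\big(\mathcal E^s(\psi^s)^{1/2}+1+\|e^s\|_*\big).$$
Finally, because $(D^s\chi^s,\chi^s)=0$,
$$(D^s\psi^s,\psi^s)=2\operatorname{Re}(D^s\chi^s,\psi^s)+(D^se^s,e^s).$$
Substituting these estimates into (4.12) proves (4.13).

### 4.6. Truncation, and proof of Lemma 5(a)

Choose $\Phi\in C_c^\infty((1/2N,2N))$ with $0\le q\Phi(q)\le1$ and $q\Phi(q)=1$ on $[1/N,N]$. Put $T\psi=\Phi(|\psi|)\psi$ and
$$Y=\{x\in\Sigma:T\psi^s(x)\ne0\}.$$

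Outside a set $\{|x|\le C_N\}$, both $|\chi^s|$ and $|G|$ are less than $1/4N$. The part of $Y$ lying there has measure tending to zero, since $\|e^s\|_4\to0$. On $\{|x|\le C_N\}$, (4.9) and (4.13) give $\psi^s-G\to0$ in measure. Hence
$$|Y|\le C_N,\qquad\|T\psi^s-TG\|_q\to0\quad(1\le q<\infty).\tag{4.14}$$

For $x\in Y$ we have $|\chi^s(x)|\le2N+|e^s(x)|$. By (4.10) and the bounds on $G$,
$$|\chi^s(x)-\chi^s(y)|\le C|\chi^s(x)|\,(|x-y|/d_x)^{3/4}\quad\text{for }|x-y|\le d_x.$$
As $T$ is bounded and Lipschitz, for $x\in Y$ and every $y\in\Sigma$ we get
$$|T\psi^s(x)-T\psi^s(y)|\le C_N\Big(|e^s(x)-e^s(y)|+(1+|e^s(x)|)\min(1,|x-y|/d_x)^{3/4}\Big).$$
Integrating and using (4.4),
$$[T\psi^s]^2\le C_N\Big([e^s]^2+\int_Y\frac{1+|e^s|^2}{d_x}\Big)\le C_N .\tag{4.15}$$

By (4.9), $|\chi^s|\ge c|x|^{-1/2}$ for $\rho\le|x|\le1$. So for a small constant $c_N>0$, we have $|e^s|^2\ge c/|x|$ on $Y\cap\{\rho\le|x|\le c_N\}$. Consequently
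$$\int_Yw\le C_N+C\int_\Sigma\frac{|e^s|^2}{|x|}\le C_N .\tag{4.16}$$
By (4.13)–(4.16) and Kato's inequality, $\eta=|T\psi^t|$ satisfies (a).

### 4.7. Proof of Lemma 5(b)

**Removing the twist.** Put
$$\tilde\psi=\langle T\psi^t,T\psi^{2t}\rangle\,T\psi^t,\qquad\chi_1=|TG|^2\,TG .$$
In $\nabla\tilde\psi$ the terms containing $a$ cancel, because $t-2t+t=0$. Thus
$$|\nabla\tilde\psi|\le C_N\big(|\nabla^t\psi^t|+|\nabla^{2t}\psi^{2t}|\big),\qquad|\tilde\psi|\le C_N|\psi^t|,$$
and so $\mathcal E(\tilde\psi)\to0$. The spinor $\tilde\psi$ is positive on $S$. By (4.14) and (4.15), $\|\tilde\psi\|_*\le C_N$ and $\|\tilde\psi-\chi_1\|_q\to0$ for $1\le q<\infty$.

Solve $\mathcal De_1=-\mathcal D\tilde\psi$, with $e_1|_\Sigma\in\mathcal P$ and $e_1|_S$ positive. By (4.6), $\mathcal E(e_1)+\|e_1\|_*^2\to0$. So $\psi_1=\tilde\psi+e_1$ is harmonic and positive on $S$, and
$$\mathcal E(\psi_1)\to0,\qquad\|\psi_1\|_*\le C_N,\qquad\|\psi_1-\chi_1\|_4\to0 .$$

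**A primitive on $\Sigma$.** It suffices to prove (b) along a further subsequence of any given subsequence. We claim that there are then negative spinors $\chi_2$ on $\Sigma$ with
$$\|\chi_2\|_{4/3}+\|\chi_2\|_4\le C_N,\qquad\|D\chi_2-\chi_1\|_{4/3}\to0 .$$

If $\sigma$ stays bounded away from zero, take $\chi_2=D^{-1}\chi_1$.

If $\sigma\to0$, the pointed surfaces $(\Sigma,p)$ converge smoothly to $\mathbb C$. Up to constant factors, $D$ acts there as $\partial_{\bar z}$ on positive spinors and as $\partial_z$ on negative spinors, and $G$ converges to $1/z$. The spinors $\chi_1$ are supported in a fixed annulus and converge smoothly to $b(|z|)/z$, for some $b\in C_c^\infty((0,\infty))$. This limit is $\partial_z$ of the smooth, compactly supported function
$$-2\int_{|z|}^\infty b(q)\,\frac{dq}q.$$
Transplanting that function to $\Sigma$ gives $\chi_2$.

In both cases, $\psi_1=D\chi_2+\xi+e_1$ on $\Sigma$, with $\|\xi\|_{4/3}\to0$.

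**A second almost parallel spinor.** Let $\psi_2$ be harmonic, with
$$\psi_2^-|_S=D_S^{-1}(\psi_1|_S),\qquad\psi_2|_\Sigma=\chi_2+e_2,\quad e_2\in\mathcal P .$$
By (2.2) and $(\Gamma e_1,e_2)=0$,
$$(D_S\psi_2,\psi_2)_S=2\operatorname{Re}(\Gamma\psi_1,\psi_2)_S=2\operatorname{Re}\big[(D\chi_2,\psi_2)+(\Gamma\xi,\psi_2)+(\Gamma e_1,\chi_2)\big].$$
On $\Sigma$ we have $(D\psi_2,\psi_2)=2\operatorname{Re}(D\chi_2,\psi_2)+\|e_2\|_*^2$. So (2.1) gives
$$Q(\psi_2,\psi_2)+\|e_2\|_*^2=2\operatorname{Re}\big[(\Gamma\xi,\psi_2)+(\Gamma e_1,\chi_2)\big]=o(1)(1+\|e_2\|_*).$$
By (4.5), $\mathcal E(\psi_2)+\|e_2\|_*^2\to0$.

**Conclusion.** Test (2.1) with $\psi_2$ and
$$\vartheta=\frac{u\,\psi_1}{\max(1,|\psi_1|^2)} .$$
The map $\psi\mapsto\psi/\max(1,|\psi|^2)$ is Lipschitz and bounded by $\min(1,|\psi|)$. The hypotheses on $u$ therefore give $\mathcal E(\vartheta)+\|\vartheta\|_*^2\le C_N$. By (2.1) and (4.5),
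$$(D_S\psi_2,\vartheta)_S-(D\psi_2,\vartheta)=Q(\psi_2,\vartheta)\to0 .$$

On $S$, the spinor $\vartheta$ is positive, so
$$(D_S\psi_2,\vartheta)_S=(\psi_1,\vartheta)_S=\int_Su\min(1,|\psi_1|^2)\le\int_Su .$$
On $\Sigma$, we have $|(De_2,\vartheta)|\le\|e_2\|_*\|\vartheta\|_*\to0$. Since $|\chi_1|\le1$, it follows that
$$(D\psi_2,\vartheta)=(\chi_1,\vartheta)+o(1)=\int_\Sigma u|\chi_1|^2+o(1).$$
As $|\chi_1|=1$ on $A_N$, this proves (b). The proofs of Proposition 4 and Theorem 1 are complete. ∎

## 5. Proof of Theorem 3

We use the quasi-spherical method of [Ba, ST], as adapted in [MX, MP]. The gain comes from averaging $\sqrt K$ instead of bounding $K$ by its minimum, and from the choice of speed along the path. Notation in this section is independent of Section 4.

**The scalar-flat extension.** Let $t:[1,\infty)\to[0,1]$ be smooth, with $t(1)=0$ and $t(r)=1$ for large $r$. Consider
$$\gamma=v^2dr^2+r^2g(t(r)).$$
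Its leaves have mean curvature $2/(rv)$. It is scalar flat with boundary mean curvature $H$ exactly when
$$2r\,\partial_rv=v^2\Delta v+\big(1+\tfrac18r^2\dot t^2|g'|^2\big)v-Kv^3,\qquad v(1,\cdot)=2/H,\tag{5.1}$$
where $\Delta$ and $K$ refer to $g(t(r))$.

Since $K>0$, ODE barriers give a positive solution for all $r$. By [Ba] and [ST, Theorem 2.1], $\gamma$ is asymptotically flat. If $m_0$ is its mass and $v^{-2}=1-2\mu/r$, then $\mu\to m_0$ uniformly and $\mu(r,\cdot)$ stays bounded in $C^2(\Sigma)$.

**The mass estimate.** Put
$$y=\operatorname{av}(1/v),\qquad b=(\operatorname{av}\sqrt K)^2\le1,\qquad k=\tfrac12\alpha r\dot t^2 .$$
Divide (5.1) by $v^2$ and average. Cauchy–Schwarz gives $y\operatorname{av}(Kv)\ge b$, and hence
$$(ry^2)'\ge b-k\,ry^2 .$$
Thus $d=r-1+\tau^2-ry^2$ satisfies $d(1)=0$ and
$$d'+kd\le1-b+k(r-1+\tau^2).$$
Both $k$ and the right side are nonnegative. Since $r(1-y^2)\to2m_0$, integration gives
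$$2m_0\le1-\tau^2+\int_1^\infty\Big(\omega(1-t)^2+\frac\alpha2\,r(r-1+\tau^2)\dot t^2\Big)dr .\tag{5.2}$$

Choose
$$\dot t=\frac{\ell}{r(r-1+\tau^2)},$$
which has total integral $1$. The second term in the integrand of (5.2) integrates to $\alpha\ell/2$. Also $1-t\le\ell\log\frac r{r-1}$, so the first term integrates to at most $\pi^2\omega\ell^2/3$.

This $t$ is not eventually equal to $1$. But $1-t=O(1/r)$, so cutting off $1-t$ far out changes the integral arbitrarily little. We can therefore arrange $m_0<m$.

**Making the end Schwarzschild.** Where $g(t(r))$ is round, any $v=(1-2\mu/r)^{-1/2}$ gives
$$\tfrac12r^2R=2\partial_r\mu-\frac{\Delta\mu}r-\frac{2\mu v^2\Delta\mu+3v^4|\nabla\mu|^2}{r^2}.$$
Let $\eta$ increase smoothly from $0$ to $1$ on $[1,2]$, with $\eta(1-\eta)\le C\eta'$. For example, take
$$\eta(q)=\Big(1+\exp\Big(\frac1{q-1}-\frac1{2-q}\Big)\Big)^{-1}.$$
Replace $\mu$ by $(1-\eta)\mu+\eta m$, with $\eta=\eta(r/r_1)$. Both $\mu$ and the constant $m$ give $R=0$, so the new metric has
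$$\tfrac12r^2R=\frac{2\eta'}{r_1}(m-\mu)+O\Big(\frac{\eta(1-\eta)}{r_1^2}\Big).$$
This is nonnegative for large $r_1$. We obtain a good extension of mass $m$.

**Nearly round metrics.** Take the straight segment from $g$ to the round metric and normalize it to have constant area; call the result $\bar g(t)$. As in [MS], pull it back by the flow of $\nabla\phi_t$, where $\Delta\phi_t=-\frac12\operatorname{tr}\bar g'$. This makes the area form constant.

Schauder estimates give $\alpha\le C\theta^2$. Also $|r_o^2K-1|\le C\theta(1-t)$, so $\omega\le C\theta^2$. Since $\ell\le1$ for $\tau\le1$, the last assertion of Theorem 3 follows. ∎

## References

- [An] M. Anderson, *Recent progress and problems on the Bartnik quasi-local mass*, arXiv:1903.03822.
- [AC] Y. Aharonov, A. Casher, *Ground state of a spin-1/2 charged particle in a two-dimensional magnetic field*, Phys. Rev. A 19 (1979). (The source of the conjugation by $\exp(sf)$ in §4.5.)
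- [Bä] C. Bär, *Lower eigenvalue estimates for Dirac operators*, Math. Ann. 293 (1992).
- [BB] C. Bär, W. Ballmann, *Boundary value problems for elliptic differential operators of first order*, Surv. Differ. Geom. 17 (2012).
- [Ba] R. Bartnik, *Quasi-spherical metrics and prescribed scalar curvature*, J. Differential Geom. 37 (1993).
- [BC] R. Bartnik, P. Chruściel, *Boundary value problems for Dirac-type equations*, J. Reine Angew. Math. 579 (2005).
- [BFM] L. Benatti, M. Fogagnolo, L. Mazzieri, *On the isoperimetric Riemannian Penrose inequality*, Comm. Pure Appl. Math. 78 (2025).
- [Br] H. Bray, *Proof of the Riemannian Penrose inequality using the positive mass theorem*, J. Differential Geom. 59 (2001).
- [CCMM] A. Cabrera Pacheco, C. Cederbaum, S. McCormick, P. Miao, *Asymptotically flat extensions of CMC Bartnik data*, arXiv:1612.05241.
- [CH] A. Chau, L. K. Han, *Bartnik mass of surfaces under a spectral non-negativity condition*, arXiv:2606.21816.
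- [CM] A. Chau, A. Martens, *On the Bartnik mass of non-negatively curved CMC spheres*, arXiv:2102.03632.
- [He] M. Herzlich, *A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds*, Comm. Math. Phys. 188 (1997).
- [HI] G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).
- [LS] C.-Y. Lin, C. Sormani, *Bartnik's mass and Hamilton's modified Ricci flow*, Ann. Henri Poincaré 17 (2016).
- [MS] C. Mantoulidis, R. Schoen, *On the Bartnik mass of apparent horizons*, arXiv:1412.0382.
- [Mi] P. Miao, *Mass, capacitary functions, and the mass-to-capacity ratio*, arXiv:2207.03467.
- [MP] P. Miao, A. Piubello, *Estimates of the Bartnik mass*, arXiv:2303.13633.
- [MWX] P. Miao, Y. Wang, N. Xie, *On Hawking mass and Bartnik mass of CMC surfaces*, arXiv:1809.04056.
- [MX] P. Miao, N. Xie, *Bartnik mass via vacuum extensions*, arXiv:1907.02039.
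- [ST] Y. Shi, L.-F. Tam, *Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature*, J. Differential Geom. 62 (2002).
- [Wi] D. Wiygul, *Second-order mass estimates for static vacuum metrics with small Bartnik data*, arXiv:2110.12771.
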